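\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[Critical collision clusters]{The critical window for collision clusters in a gas of hard discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82C40, 60K35, 05C80}
\keywords{hard discs, Boltzmann--Grad limit, dynamical clusters, gelation, critical random graphs, scaling window, surplus}

\begin{abstract}
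Join two particles of a gas by an edge each time they collide. Simulations by Gabrielov, Keilis-Borok, Sinai and Zaliapin show that for hard discs the components of this graph go through an abrupt transition, much like the one in the Erd\H{o}s--R\'enyi random graph. For Newtonian dynamics the statistics of these clusters have been derived only for short times. We determine their critical behavior for the equilibrium gas of about $n$ discs of diameter $1/n$ on the unit torus. The transition takes place in a window of width $n^{-1/3}$ around the gelation time predicted by kinetic theory. At each time in the window the cluster sizes, divided by $n^{2/3}$, converge jointly with the numbers of recollisions to Aldous's limit for the critical random graph. The main step is to erase a sparse family of collisions and to show that they join the remaining pieces according to a matching which is asymptotically uniform in total variation.
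\end{abstract}

\maketitle

\section{Introduction}

Over a bounded time interval a gas splits into groups of particles that do not interact with one another. These \emph{dynamical clusters} go back to Bogolyubov, and Sinai \cite{Sinai} used them to construct the dynamics of infinite systems. To define them, let $G_n(t)$ be the multigraph with one vertex for each particle and one edge for each collision during $[0,t]$. The clusters are its components. The \emph{surplus} of a component $\CC$ is its number of edges minus $|\CC|-1$. It counts the recollisions, that is, the collisions between particles which were already in the same cluster. The question is how the clusters grow when there are about $n$ particles and each collides at a rate of order one. It has been studied in three settings.

\smallskip\noindent
(a) {\bf Independent collisions.} If every pair collides at rate $1/n$, then $G_n(t)$ is the Erd\H{o}s--R\'enyi graph. Aldous \cite{Aldous} proved that at time $1+\lambda n^{-1/3}$ the component sizes divided by $n^{2/3}$, and the surpluses, converge to a limit built from the excursions of a Brownian motion with parabolic drift.

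\smallskip\noindent
(b) {\bf Kinetic and stochastic models.} Patterson, Simonella and Wagner \cite{PSW1,PSW2} formally derived the cluster distribution associated with the Boltzmann equation and with Kac's model. They showed that for Maxwell molecules it loses mass at a finite time. Heydecker and Patterson \cite{HP} proved the transition for a class of stochastic models with bilinear merging rates.

\smallskip\noindent
(c) {\bf Newtonian dynamics.} Gabrielov, Keilis-Borok, Sinai and Zaliapin \cite{GKSZ} simulated a dilute gas of hard discs. They observed a sharp transition, with the Erd\H{o}s--R\'enyi exponent $5/2$ for the cluster sizes; see also \cite{MB}. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS1} derived the kinetic description of the clusters from hard spheres for short times, by an expansion which requires the clusters to stay small.

\smallskip
The transition in (c) is believed to be universal \cite{PSW1}. We prove that for hard discs at equilibrium it has exactly the scaling limit in (a). The difficulty is that only the initial condition is random. Edges cannot be resampled one at a time, and adding a particle destroys some collisions while creating others. Moreover a critical cluster contains about $n^{2/3}$ particles, far more than estimates on propagation of chaos can follow. The proof has three parts.

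\begin{enumerate}[(a)]
\item We single out a pattern of three collisions, called a bridge, and mark bridges at random so that the kinetic cluster regenerates at each marked one. This gives its critical exponents (Theorem \ref{thm:tree}).
\item We estimate the probability that the gas avoids a randomly grown tree of trajectories, with an error $n^{-1+o(1)}$ on any bounded time interval (Theorem \ref{thm:avoid}). It follows that near the critical time, cutting the marked bridges breaks the gas into pieces of size $n^{o(1)}$ with known statistics.
\item The same estimate shows that, given these pieces, the marked bridges join them as in a configuration model, up to $o(1)$ in total variation (Theorem \ref{thm:match}). The scaling limit (Theorem \ref{thm:main}) follows.
\end{enumerate}

Section \ref{sec:def} describes the gas and the limit objects, and Section \ref{sec:results} states the results. The proofs occupy Sections \ref{sec:tree}--\ref{sec:coupling}.

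\section{Definitions and Notation}\label{sec:def}

\subsection{Notation}
Put $\eps=1/n$ and $V=(\log n)^{2/3}$. We write $a\lesssim b$ if $a\le n^{o(1)}b$, where the factor $n^{o(1)}$ is deterministic and uniform in the other variables. For example $\log n\lesssim 1$ and $e^{CV}\lesssim1$. An event is \emph{negligible} if its probability is $O(n^{-A})$ for every $A$, and holds whp if its probability tends to one. The time horizon $T$ stays in a compact subset of $(0,\infty)$, and $[k]=\{1,\dots,k\}$.

Let $\T=\R^2/\mathbb Z^2$. A \emph{segment} is a uniform motion $t\mapsto\gamma(t)\in\T$ on a subinterval of $[0,T]$. When we evaluate $\gamma$ outside that interval we extend the motion. Two segments \emph{meet} if they are within distance $\eps$ at some time in both intervals. Contact at the instant of a collision in which both take part is not counted. A family of segments is \emph{self-avoiding} if no two of them meet. Put
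\[
M(v)=\frac1{2\pi}e^{-|v|^2/2},\qquad \nu(v)=2\int|v-v_*|M(v_*)\,dv_* .
\]
For a family $W$ of segments, $\nu(W)$ is the sum over $W$ of $\nu(\text{velocity})\times\text{duration}$.

\subsection{The hard disc gas}
The initial configuration is a Poisson process on $\T\times\R^2$ with intensity $nM(v)\,dx\,dv$, conditioned to be \emph{admissible}, meaning that all positions are more than $\eps$ apart. The points are the centers and velocities of discs of diameter $\eps$, which move freely and collide elastically. If a disc at $x$ with velocity $v$ hits a disc at $x+\eps\zeta$ with velocity $v_*$, where $|\zeta|=1$, then $v_*$ and the outgoing velocities $v',v_*'$ can be written
\begin{equation}\label{eq:coll}
v_*=v-w\zeta+u\zeta^\perp,\qquad v'=v-w\zeta,\qquad v_*'=v+u\zeta^\perp,\qquad w>0,\ u\in\R .
\end{equation}
The flow is almost surely well defined \cite{Alex} and preserves the law of the configuration. We write $\omega$ for the trajectory, and also for the configuration at a time that is clear from the context. For later use each particle carries an independent uniform \emph{label} in $\R/\mathbb Z$, which does not affect the motion. The clusters at time $t$, in decreasing order of size, are $\CC_1(t),\CC_2(t),\dots$, and $\xi_i(t)$ is the surplus of $\CC_i(t)$.

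We use two standard identities. At any fixed time, for $\Phi\ge0$,
\begin{equation}\label{eq:gnz}
\E\sum_{z_1,\dots,z_k\in\omega}^{\ne}\Phi(z,\omega)=n^k\int\prod_{i=1}^kM(v_i)\,dx_i\,dv_i\ \E\big[\Phi(z,\omega\cup z);\ \omega\cup z\text{ admissible}\big].
\end{equation}
In particular the factorial moment measures are at most those of the Poisson process, and the number $N$ of particles has $\E N\le n$. Next let $\sigma$ be a fixed segment with velocity $a$. Sum over the times $t$ at which a center enters the disc of radius $\eps$ around $\sigma(t)$. Computing the flux of the invariant measure and using \eqref{eq:gnz} gives
\begin{equation}\label{eq:flux}
\E\sum_t\Phi(t,\omega)=\int dt\,d\zeta\,dv\,\big((a-v)\cdot\zeta\big)_+M(v)\ \E\big[\Phi(t,\omega^z);\ \text{admissible}\big].
\end{equation}
Here $\omega^z$ is the trajectory obtained by adding the particle $z=(\sigma(t)+\eps\zeta,v)$ at time $t$ and running the dynamics in both directions. The same flux computation for pairs bounds the expected number of collisions that produce a speed above $V$ by $Cne^{-V^2/4}$. So the event that some speed exceeds $V$ during $[0,T]$ is negligible.

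\subsection{The Boltzmann tree}
A \emph{ray} with velocity $v$ is a segment grown forward or backward in time for an exponential duration of rate $\nu(v)$, and stopped if it reaches time $0$ or $T$. If it ends inside $(0,T)$, then its end $q=(t_q,x_q,v)$, together with its direction, is a \emph{site}.

At a forward site draw a collision \eqref{eq:coll} from the law $\nu(v)^{-1}M(v_*)\,w\,dw\,du\,d\zeta$. Start three new rays, forward from $(x_q,v')$ and $(x_q+\eps\zeta,v_*')$ and backward from $(x_q+\eps\zeta,v_*)$. They form the \emph{star} at $q$. At a backward site do the same with time reversed.

Begin with a root particle at time $0$, with uniform position and velocity law $M$. Grow its forward ray, and attach independent stars at all sites. The result is the \emph{Boltzmann tree} $\TT_T$, the equilibrium case of the kinetic cluster of \cite{PSW1}. Each collision brings in one new particle, with an independent label, and $|\TT_T|$ is the number of particles. The trees can be coupled so that they increase with $T$. Define
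\[
\chi_1(t)=\E|\TT_t|,\qquad \chi_2(t)=\E|\TT_t|^2,\qquad t_c=\sup\{t:\chi_1(t)<\infty\}.
\]
These quantities do not depend on $n$.

\subsection{Aldous's limit}
Let $B$ be a standard Brownian motion, $B_\lambda(s)=B(s)+\lambda s-s^2/2$, and $\hat B_\lambda(s)=B_\lambda(s)-\min_{[0,s]}B_\lambda$. Given $B$, take a Poisson process with intensity $\hat B_\lambda(s)\,ds$. Let $X_1(\lambda)>X_2(\lambda)>\cdots$ be the lengths of the excursions of $\hat B_\lambda$, and let $Y_i(\lambda)$ be the number of Poisson points in the $i$-th of them.

\section{Results}\label{sec:results}

The first theorem provides the constants in the scaling.

\begin{Theorem}[{\bf Gelation of the Boltzmann tree}]\label{thm:tree}
We have $0<t_c<\infty$, and $\TT_t$ is infinite with positive probability for every $t>t_c$. The limits
\[
\alpha=\lim_{t\uparrow t_c}(t_c-t)\chi_1(t),\qquad\beta=\lim_{t\uparrow t_c}\frac{\chi_2(t)}{\chi_1(t)^3}
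\]
exist and lie in $(0,\infty)$.
\end{Theorem}

\begin{Theorem}[{\bf Hard discs: convergence in the critical window}]\label{thm:main}
Fix $\lambda\in\R$ and let $T_n=t_c+\alpha\beta^{2/3}\lambda n^{-1/3}$. Then
\[
\Big(\big(\beta^{1/3}n^{-2/3}|\CC_i(T_n)|\big)_{i\ge1},\ \big(\xi_i(T_n)\big)_{i\ge1}\Big)\ \stackrel d\longrightarrow\ \Big(\big(X_i(\lambda)\big)_{i\ge1},\ \big(Y_i(\lambda)\big)_{i\ge1}\Big),
\]
with the $\ell^2$ topology for the sizes and the product topology for the surpluses.
\end{Theorem}

Since clusters only grow, the theorem identifies the window. In probability, $n^{-2/3}|\CC_1(t_n)|$ tends to $0$ if $n^{1/3}(t_n-t_c)\to-\infty$, and to $\infty$ if $n^{1/3}(t_n-t_c)\to+\infty$.

\subsection{Background}
\begin{enumerate}[(a)]
\item {\bf Hard spheres over long times.} Results beyond Lanford's short time include the motion of a tagged particle \cite{BGS}, equilibrium correlations \cite{BGSS2}, and the derivation of the Boltzmann equation by Deng, Hani and Ma \cite{DHM}. Pulvirenti and Simonella \cite{PS} bounded backward clusters for all times. These follow chains of collisions in one time direction only and have no transition. To our knowledge nothing was known rigorously about the size of dynamical clusters at the critical time. Section \ref{sec:insert} uses three devices from this literature: the short-time bound on clusters, the division of time into layers, and the collision bound of \cite{BFK}.

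\item {\bf Critical random graphs.} Bhamidi, Budhiraja and Wang \cite{BBW} obtained the window of bounded-size rules by contracting barely subcritical components, and expressed the scaling through the constants $\alpha$ and $\beta$. We use both ideas, and the term blob from \cite{BBSW}. In those papers later edges are supplied by fresh randomness. Theorem \ref{thm:match} takes the place of that step. Our marking is a form of Nummelin's splitting \cite{Num}, and Lemma \ref{lem:stein} is a Stein--Chen argument with Palm measures, as in \cite{BB}.

\item {\bf Open questions.} We do not treat dimension three. There one expects about $n^{1/2}$ short cycles of collisions, against $n^{o(1)}$ here, and our argument cannot discard that many. We also do not treat data out of equilibrium, or the joint law at several values of $\lambda$, which should be given by the multiplicative coalescent.
\end{enumerate}

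\subsection{Organization of the paper}
Section \ref{sec:tree} introduces bridges and proves Theorem \ref{thm:tree}. Section \ref{sec:insert} shows that an extra particle disturbs only $n^{o(1)}$ others, and Section \ref{sec:avoid} deduces the avoidance estimate. Section \ref{sec:blobs} uses it to count the pieces of the gas. Section \ref{sec:coupling} makes the comparison with the configuration model and proves Theorem \ref{thm:main}.

\section{The Boltzmann tree near criticality}\label{sec:tree}

\subsection{Liouville measure and the mean operator}
A \emph{piece} of $\TT_T$ consists of a finite subtree of collisions starting from the root, the rays that lead to these collisions, and some of the rays that run from them to time $0$ or $T$. The other rays are left unexplored. A piece with $k$ particles defines a motion of $k$ particles on $[0,T]$ in which exactly its collisions take place and overlaps are ignored.

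\begin{Lemma}\label{lem:liouville}
For pieces $W$ of a given combinatorial type, use as local coordinates the states $(x_i,v_i)_{i\le k}$ of this motion at any one time. The probability that $\TT_T$ begins with $W$ is
\begin{equation}\label{eq:liouville}
n^{k-1}e^{-\nu(W)}\prod_{i=1}^kM(v_i)\,dx_i\,dv_i .
\end{equation}
\end{Lemma}

\begin{proof}
The motion preserves Lebesgue measure and energy, so the choice of time is immaterial. The exponential is the probability that the explored rays survive. For the other factors we add one collision at a time. On a forward ray use the states at time $0$. Those of the old particles do not change, and the new particle has $n\,dx_*\,dv_*=dt\,w\,dw\,du\,d\zeta$. Multiplied by $M(v_*)$, this is the rate of the new collision. On a backward ray use the states at time $T$.
\end{proof}

The expression \eqref{eq:liouville} does not refer to the root, and it also holds for the tree grown backward from a root at time $T$. We call this \emph{re-rooting}.

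Forget the positions, rescale time to $(0,1)$, and give the space of sites the finite measure $\mu=dt\,\nu(v)M(v)\,dv$, summed over the two directions. Let $Af(q)$ be the expected sum of $f$ over the sites created by the star at $q$.

\begin{Lemma}\label{lem:A}
For $1<p<\infty$ the operator $A$ is compact on $L^p(\mu)$, and it is a $C^1$ function of $T$ in operator norm. Moreover $0<t_c<\infty$.
\end{Lemma}

\begin{proof}
Write $A=QF$. The operator $Q$ is the sum of the three Markov kernels which send $v$ to $v'$, $v_*'$ and $v_*$, the last one reversing the direction. Each preserves $\nu M\,dv$ and is compact on $L^2(\nu M\,dv)$. This is the compactness of the integral parts of the linearized collision operator \cite{Grad,LS}. The operator $F$ is the one-sided convolution in time with $T\nu e^{-T\nu s}$. The first two $T$-derivatives of this kernel are bounded in $L^1(ds)$ uniformly in $\nu$, which gives the smoothness.

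Approximate the velocity kernels in norm by finite rank kernels built from bounded functions with compact support. Each approximation $Q'$ makes $Q'F$ a Hilbert--Schmidt operator of norm $O(T)$. So $A$ is compact on $L^2$, and $\|A\|\to0$ as $T\to0$, whence $t_c>0$. As $A$ is bounded on $L^1$ and $L^\infty$, it is compact on $L^p$ by interpolation.

Finally let $\nu_0=\min\nu>0$. A particle followed from time $T/2$ to either end of $[0,T]$ has at least a Poisson$(\nu_0T/2)$ number of collisions. Each partner can be followed in the opposite direction through time $T/2$, and the argument repeats. For $\nu_0T>2$ the tree thus contains a supercritical branching process.
\end{proof}

\subsection{Bridges and blobs}\label{sec:bridges}
From now on $T\in[t_c/2,2t_c]$. The following definitions apply both to the tree and to the gas. A \emph{bridge} consists of four particles $i,j,i_*,j_*$ such that:
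\begin{itemize}
\item $i$ collides with $i_*$ at a time $t<T/3$, and $j$ collides with $j_*$ at a time $t'<T/3$;
\item the next collision of $i$ and of $j$ is with each other, at a time $t''>2T/3$, and it is the last for both;
\item $i_*$ and $j_*$ have no other collision in $[0,T]$.
\end{itemize}
Any one of the three collisions determines the bridge, and contains the last collision of some of its particles. So different bridges share no collision and no particle. We call $i_*,j_*$ the \emph{helpers} and the collision at time $t''$ \emph{central}. The \emph{ports} $s=(t,x,v)$ and $s'=(t',x',v')$ record the time, position and incoming velocity of $i$ and of $j$ when they hit their helpers. The \emph{link} $g$ is the family of eight segments formed by the paths of the helpers and the paths of $i,j$ after their ports.

Let $a,a'$ be the velocities with which $i,j$ leave their ports, let $u,u'$ be the parameters in \eqref{eq:coll} at the ports, and let $\zeta$ be the impact vector of the central collision. At a port the measure $w\,dw\,du\,d\zeta$ of \eqref{eq:coll} equals $da\,du$, by polar coordinates. The central collision imposes
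\begin{equation}\label{eq:central}
a'=\frac{x+(t''-t)a+\eps\zeta-x'+k}{t''-t'}\quad\text{for some }k\in\mathbb Z^2,
\end{equation}
so that $da'=\eps((a-a')\cdot\zeta)_+(t''-t')^{-2}dt''d\zeta$. The Lebesgue measure of the four particles is therefore given by $n^4\prod dx_i\,dv_i=n\,ds\,ds'\,\Lambda_{ss'}(dg)$, where $ds=dt\,dx\,dv$ and
\[
\Lambda_{ss'}(dg)=\sum_{k\in\mathbb Z^2}\frac{((a-a')\cdot\zeta)_+}{(t''-t')^2}\,dt''\,d\zeta\,da\,du\,du' .
\]
Changing variables from $a$ to $a'$ shows that this is symmetric in the two ports.

We keep only the bridges with $|v|,|v'|,|u|,|u'|\le1$ and $|a|,|a'|\le V_0:=100/t_c$. The total mass $\|\Lambda_{ss'}\|$ then lies between two positive constants. For the lower bound, take $|a|\le V_0/4$ and note that the lattice \eqref{eq:central} has a point within $V_0/8$ of $-V_0\zeta/2$. Let $\rho_{ss'}=\Lambda_{ss'}/\|\Lambda_{ss'}\|$. Let $\Pi$ denote the uniform law on $(0,T/3)\times\T\times\{|v|\le1\}$, and also its density. Set
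\[
m(g)=\frac{\kappa\,\Pi(s)\Pi(s')\,e^{\nu(g)}}{\|\Lambda_{ss'}\|\prod_{i=1}^4M(v_i)},
\]
where the constant $\kappa>0$ is so small that $m\le1/2$ for all $T$ and all large $n$. The point of this choice is the identity
\begin{equation}\label{eq:bridge}
m(g)\,n^4\prod_{i=1}^4M(v_i)\,dx_i\,dv_i=n\kappa\,e^{\nu(g)}\,\Pi(ds)\,\Pi(ds')\,\rho_{ss'}(dg).
\end{equation}

Given $\delta\in(0,1]$, a bridge is \emph{marked} if the sum of the labels of its helpers lies in $[0,\delta m(g))$. From now on the words port and helper refer to marked bridges only. Delete the central collisions of the marked bridges from the collision graph. The components that remain are the \emph{blobs}. A blob has a size $S$ and a number $D$ of ports. It contains $D$ helpers, and $2D\le S$.

By Lemma \ref{lem:liouville} and \eqref{eq:bridge}, a forward site $s$ of the tree is a port, with far port $s'$ and link $g$, with probability
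\begin{equation}\label{eq:regen}
\delta\psi(s)\,\Pi(ds')\,\rho_{ss'}(dg),\qquad\psi(s)=\frac{\kappa\Pi(s)}{\nu(v)M(v)} .
\end{equation}
We put $\psi=0$ at backward sites. Likewise the root is a helper with probability $\delta\kappa$, and then its bridge has law $\Pi(ds)\Pi(ds')\rho_{ss'}(dg)$. Every other marked bridge is entered from the root through a port.

So the far port is independent of everything on the near side of the link. The blobs beyond it form a single-type Galton--Watson tree. Let $S^*$ be the size of the blob at a far port, and $D^*$ its number of further ports. In expectations for the tree, $(S,D)$ refers to the blob of the root. When the blobs are finite, re-rooting shows that given $(S,D)$ the root is a helper with probability $D/S$. Hence
\begin{equation}\label{eq:reroot}
\E\Big[\frac DS\,h(S,D)\Big]=\E\Big[\frac{D\,h(S,D)}{S-D};\ \text{root not a helper}\Big]=\delta\kappa\,\E\,h(S^*,D^*+1).
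\end{equation}

\subsection{Proof of Theorem \ref{thm:tree}}
In this subsection $\delta=1$. Put $R(T)=\E D^*$.

\begin{Proposition}\label{prop:blob}
For each $j$, the $j$-th moments of $S$ and $S^*$ are bounded for $T$ in a neighborhood of $t_c$. There the laws of $(S,D)$ and $(S^*,D^*)$ are continuous in $T$ and do not depend on $n$. The function $R$ is $C^1$ near $t_c$, with $R(t_c)=1$ and $R'(t_c)>0$.
\end{Proposition}

We first deduce the theorem. At $T=t_c$ let $\bar S=\E S^*$ and $\varsigma^2=\E D^*(D^*-1)$. We have $\varsigma^2>0$, since $D^*$ has mean one and vanishes with positive probability.

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Just above $t_c$ we have $R>1$, so the tree survives. Below $t_c$, the number $N^*$ of particles beyond a central collision is distributed as $S^*$ plus the sum of $D^*$ independent copies of $N^*$. As $T\uparrow t_c$ this gives
\[
\E N^*\sim\frac{\bar S}{1-R},\qquad\E(N^*)^2\sim\frac{\varsigma^2\bar S^2}{(1-R)^3}.
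\]
Also $|\TT_T|$ is $S$ plus the sum of $D$ independent copies of $N^*$, and $\E D\to\kappa\bar S$ by \eqref{eq:reroot}. Thus $\chi_1\sim\kappa\bar S^2/(1-R)$ and $\chi_2\sim\kappa\varsigma^2\bar S^3/(1-R)^3$, and the theorem holds with
\begin{equation}\label{eq:ab}
\alpha=\frac{\kappa\bar S^2}{R'(t_c)},\qquad\beta=\frac{\varsigma^2}{\kappa^2\bar S^3}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blob}]
\emph{Step 1: exponential decay.} Call a descending path of sites \emph{open} if it never enters a marked bridge through one port and leaves through the other. Let $A_kf(q)$ be the expected sum of $f$ over the ends of open paths of length $k$ from $q$. Let $\phi$ be the $\mu$-density of the end site of a backward ray started from $\Pi$. Both $\phi$ and $\psi$ are bounded and smooth in $T$. By \eqref{eq:regen}, crossing a marked bridge takes three steps and has mean operator $\Theta f=\psi\langle\phi,f\rangle$. Bridges are disjoint, so inclusion--exclusion over the marked bridges on a path gives, for small $|z|$,
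\[
H(z):=\sum_{k\ge0}z^kA_k=(I-zA+z^3\Theta)^{-1}.
\]
In particular each $A_k$ is continuous in $T$. We also have $R=\sum_k\langle\phi,A_k\psi\rangle$. For $T<t_c$ the finiteness of $\chi_1$ forces $R<1$, so $R(t_c)\le1$ by Fatou's lemma.

Take $T=t_c$ and $1<p<\infty$. By the analytic Fredholm theorem, $H$ extends meromorphically to $\mathbb C$ as a family of operators on $L^p(\mu)$. Suppose that its series has radius of convergence $z_0\le1$. The $A_k$ are positive, so $\|H(z)\|\le\|H(|z|)\|$ for $|z|<z_0$. Hence $z_0$ is a pole, of order $l$ say, and $(z_0-z)^lH(z)$ tends to a nonzero positive operator as $z\uparrow z_0$.

The kernel $A^2$ has an almost everywhere positive density, because a star can send a ray with any velocity in either direction. So $(A^*)^2\phi$ and $A^2\psi$ are bounded and almost everywhere positive, and $\langle\phi,A^2H(z)A^2\psi\rangle\to\infty$ as $z\uparrow z_0$. On the other hand $A_{k+4}\ge\frac14A^2A_kA^2$. Indeed, adding two steps at each end of a path completes at most two bridges, and $m\le 1/2$. Therefore $\langle\phi,A^2H(z)A^2\psi\rangle\le4R\le4$, a contradiction.

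Thus $I-zA+z^3\Theta$ is invertible on a closed disc of radius larger than one, and this persists for $T$ near $t_c$. For such $T$,
\begin{equation}\label{eq:decay}
\|A_k\|_{L^p\to L^p}\le C_pe^{-c_pk},
\end{equation}
and $R=\langle\phi,H(1)\psi\rangle$ is $C^1$.

\emph{Step 2: moments.} We use a tree-graph bound as in \cite{AN}. Let $h_j(q)$ be the $j$-th moment of the number of open paths from $q$. Split a $j$-tuple of paths at its last common site. The three subtrees below that site are conditionally independent, and each receives fewer than $j$ of the paths. With $abc\le a^3+b^3+c^3$ this gives
\[
h_j\le C_j\,H(1)\Big(1+\sum_{i<j}A(h_i^3)\Big).
\]
By \eqref{eq:decay} and induction, for each $j$ and $p$ the norm $\|h_j\|_p$ is bounded near $t_c$. The first site below the root or below a far port has a bounded $\mu$-density, so the moment bounds follow.

The probability of a given finite combinatorial shape of the blob is, by inclusion--exclusion over the marks, a finite signed sum of integrals in which marked bridges enter only through $\psi(s)\Pi(ds')$. These integrals involve neither positions nor $n$, and are continuous in $T$ by dominated convergence.

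\emph{Step 3: the derivative.} Whenever $R<1$ we have $\chi_1=\E S+\E D\,\E S^*/(1-R)$. If $R(t_c)<1$, then $\chi_1$ would be finite beyond $t_c$. So $R(t_c)=1$, and $\chi_1$ is of order $(1-R)^{-1}$ just below $t_c$.

Let $\chi(T,v)$ be the mean size of the tree grown backward from a root with velocity $v$ at time $T<t_c$. By re-rooting, the expected number of particles of $\TT_T$ with final velocity in $dv$ is $\chi(T,v)M(v)\,dv$. Counting the particles gained through a single collision in $(T,T+h)$ gives
\[
\liminf_{h\downarrow0}\frac{\chi_1(T+h)-\chi_1(T)}h\ge2\iint|v-v_*|\,\chi(T,v)\chi(T,v_*)M(v)M(v_*)\,dv\,dv_* .
\]
For $|v|\le1$ the backward tree reaches a port in two steps with probability at least a constant. So $\chi(T,v)\ge c\,\E N^*\ge c'\chi_1(T)$. The monotone function $-1/\chi_1$ therefore has derivative at least $c''>0$ almost everywhere just below $t_c$. It follows that $\chi_1(T)\le C/(t_c-T)$, and so $R'(t_c)>0$.
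\end{proof}

\subsection{Barely subcritical blobs}
For the proof of Theorem \ref{thm:main} we take
\begin{equation}\label{eq:param}
T=T_n,\qquad K=\lceil n^{\eta_n}\rceil,\qquad\delta=K^{-1/4},
\end{equation}
where $\eta_n\to0$ so slowly that $K\to\infty$, the next lemma holds, and one further condition in Section \ref{sec:match} is met. Thus $K\lesssim1$ and $1/\delta\lesssim1$.

\begin{Lemma}\label{lem:delta}
If $\eta_n\to0$ slowly enough, then with the parameters \eqref{eq:param},
\[
\E S^*\sim\frac{\bar S}\delta,\qquad\E(D^*-1)^2\sim\frac{\varsigma^2}\delta,\qquad\E(D^*-1)=\frac{(\lambda+o(1))\,\kappa^{-1/3}\varsigma^{4/3}}{\delta\,n^{1/3}},
\]
and $\E[S^3;S>K]\le\eps$. The event that the blob of the root contains a speed above $V$ is negligible.
\end{Lemma}

\begin{proof}
A bridge marked for the parameter $1$ is marked for the parameter $\delta$ with probability $\delta$, independently of everything else. So a blob is a Galton--Watson tree of blobs for the parameter $1$, with mean offspring $(1-\delta)R$. Put $b=1-(1-\delta)R$. Since $R-1=O(n^{-1/3})$, we have $b\sim\delta$. Conditioning on the first generation gives
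\[
\E S^*\sim\bar S/b,\qquad\E D^*=\delta R/b=1+(R-1)/b,\qquad\E D^*(D^*-1)\sim\varsigma^2/b .
\]
The three asymptotics follow, because $R'(t_c)\alpha\beta^{2/3}=\kappa^{-1/3}\varsigma^{4/3}$ by \eqref{eq:ab}.

The same recursion gives $\E S^j\le C_j\delta^{-(2j-1)}$ by induction on $j$. If $\eta_n$ is a small constant, the tail bound follows for large $n$ by taking $j$ large. A diagonal argument allows $\eta_n\to0$. Finally, by \eqref{eq:decay} with $p=2$, the expected number of collisions in the blob that involve a speed above $V$ is at most $C\delta^{-1}e^{-V^2/5}$.
\end{proof}

\section{Inserting particles into the gas}\label{sec:insert}

We modify the gas in two ways. The first is the trajectory $\omega^z$ of \eqref{eq:flux}. For the second, let $s_j=(t_j,x_j,v_j)$, $j\in[K]$, be independent with law $\Pi$, and independent of $\omega$. We call them \emph{sources}. For $J\subset[K]$, let $\omega^J$ be obtained by running the dynamics backward from the configuration of $\omega$ at time $T$, and adding the particle $(x_j,v_j)$ on reaching time $t_j$, for each $j\in J$. It is defined if all these insertions are admissible. In this section and the next, $K\lesssim1$ is arbitrary.

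For two trajectories, let $\Gamma(\omega,\omega')$ be the family of segments that are traced by exactly one of them. Put $\Gamma^J=\Gamma(\omega,\omega^J)$.

\begin{Proposition}\label{prop:insert}
\begin{enumerate}[\upshape(i)]
\item Insert $z=(x,v)$ at time $t$, where $t,x$ are fixed and $v$ has law $M$. Outside a negligible event, the following holds if the insertion is admissible. All speeds in $\omega$ and $\omega^z$ are at most $V$, all but $\lesssim1$ particles have the same path and collisions in both, and $\Gamma(\omega,\omega^z)$ has $\lesssim1$ segments.
\item Fix $J\subset[K]$. Outside an event of probability $\lesssim\eps$, the trajectory $\omega^J$ is defined, all speeds are at most $V$, and $\Gamma^J$ has $\lesssim1$ segments.
\end{enumerate}
\end{Proposition}

Call a finite set of particle states \emph{$\tau$-connected} if it is a union $Z_1\cup Z_2$, not necessarily disjoint, with the following property. When $Z_1$ and $Z_2$ are each run in isolation for time $\tau$, the union of the two collision graphs is connected.

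\begin{Lemma}\label{lem:short}
At a fixed time, the expected number of $\tau$-connected sets of $k$ particles of $\omega$, all with speeds at most $V$, is at most $3n(C_0V\tau)^{k-1}$.
\end{Lemma}

\begin{proof}
Use \eqref{eq:gnz}, and fix the velocities and one of the $3^k$ choices of $(Z_1,Z_2)$. There are $k-1$ successive times at which a collision in one of the runs merges two components of the union graph. Until then these components evolve autonomously in both runs, and translating one of them commutes with its evolution. Use their relative translation as the next variable of integration. Given the earlier variables, the translations that produce a merger during $dt$ have total measure at most $2\eps\sum|v_a-v_b|\,dt$. The sum is over both runs and all pairs of particles, so by conservation of energy this is at most $4\eps k^2V\,dt$. The expectation is therefore at most
\[
\frac{(3n)^k}{k!}\cdot\frac{(4\eps k^2V\tau)^{k-1}}{(k-1)!}\le3n(C_0V\tau)^{k-1}.\qedhere
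\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:insert}]
Starting from time $t$, divide $[0,T]$ in both directions into $O(V)$ layers of length at most $\tau=1/(2C_0V)$. Put $L=(\log n)^2$. Call a trajectory \emph{regular} if its speeds are at most $V$, if it has no $\tau$-connected set of size at least $L$ at the start of any layer (in the direction of that layer), and if each particle has $\lesssim1$ collisions.

The event that $\omega$ is not regular is negligible. For the second condition this is Lemma \ref{lem:short}. For the third, recall that the number of collisions among $k$ equal balls in Euclidean space is bounded by a function of $k$ alone \cite{BFK}. Let $k\to\infty$ so slowly that this bound and $k$ are at most $\log n$, and use time windows of length $n^{-1/\sqrt k}$. By Lemma \ref{lem:short}, outside a negligible event every cluster formed within a window has fewer than $k$ particles. It has small diameter and so lifts to the plane. The number of windows is $\lesssim 1$, which proves the claim.

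Now take two regular trajectories that differ by one particle at time $t$. Suppose that at the start of a layer all but $d$ \emph{special} particles have the same state in both. Consider the clusters that each trajectory forms during the layer. They have size less than $L$, so those containing a special particle cover at most $2dL$ particles. A connected family of the remaining clusters of the two trajectories is a $\tau$-connected set, so it covers fewer than $L$ particles. Hence the components of the union graph that contain a special particle cover at most $4dL^2$ particles. Declare these special. All other particles move identically in both trajectories during the layer. At the end there are at most $(4L^2)^{O(V)}\lesssim1$ special particles, each with $\lesssim1$ segments.

For (i), translation invariance allows us to take $x$ uniform. By \eqref{eq:gnz} the law of $\omega^z$, on the admissible event, has density $N/n$ with respect to that of $\omega$. So both are regular outside a negligible event.

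For (ii), condition on the source times and add the sources one at a time, in decreasing order of time. Let $h(v)=\ind_{|v|\le1}/(\pi M(v))$, a bounded function with $M$-mean one. Stop if an insertion is not admissible, or if $n^{-1}\sum_ih(v_i)>1+1/K$ just after it. By \eqref{eq:gnz} and stationarity, on the event that we have not stopped, the configuration after $j$ insertions has density at most $(1+1/K)^j\le3$ with respect to equilibrium. Consequently each insertion is inadmissible with probability $O(\eps)$, and the second cause of stopping is negligible by a Chernoff bound. For the same reason, the backward trajectories from $t_j$ with and without the new particle are regular outside a negligible event. Summing over the insertions proves (ii).
\end{proof}

\section{Avoidance probabilities}\label{sec:avoid}

A family $W$ of segments should be avoided by the gas with probability about $e^{-\nu(W)}$. We need this to relative accuracy $n^{-1+o(1)}$, on average over $W$, even when $e^{-\nu(W)}$ is smaller than every power of $n$.

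A \emph{probing scheme} is a random sequence of families of segments $P_1,\dots,P_K$, called probes, which together with the sources is independent of $\omega$. It is adapted to a filtration $(\FF_l)$, where $\FF_0$ is generated by the sources. All speeds are at most $V$, and a probe may be empty. The first probe may be the root ray of the Boltzmann tree. Otherwise $\FF_{l-1}$ determines two \emph{anchors}: a site $q$, which is a source or the end of an earlier ray, and a source $s'$ not used before. We require that
\begin{itemize}
\item given $\FF_{l-1}$, the law of $P_l$ restricted to nonempty probes is at most twice the law of the star at $q$, plus the law $\rho_{qs'}$ of a link if $q$ is a forward site in the support of $\Pi$;
\item the unused sources remain independent with law $\Pi$, given $q$ and the probes drawn so far.
\end{itemize}
Links create no sites. Put $W=\bigcup_lP_l$.

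\begin{Theorem}\label{thm:avoid}
\begin{enumerate}[\upshape(i)]
\item For any probing scheme and any $\FF_K$-measurable $\Phi\in[0,1]$ and $d\in\{0,\dots,K\}$,
\[
\E\big[\Phi\,e^{\nu(W)};\ \omega^{[d]}\text{ is defined and does not meet }W\big]\ge\E\Phi-n^{-1+o(1)}.
\]
\item Let $Z_{12|34}$ be the integral of $e^{\nu(g)+\nu(g')}\rho_{s_1s_2}(dg)\rho_{s_3s_4}(dg')$ over the pairs of links such that $g\cup g'$ is self-avoiding and is not met by $\omega^{[4]}$. Set $Z_{12|34}=0$ if $\omega^{[4]}$ is not defined. Then $\E(Z_{12|34}-1)^2\lesssim\eps$.
\end{enumerate}
\end{Theorem}

\subsection{Geometric estimates}
Write $\Delta(r)=\eps/(\eps+|r|)$ for a number or vector $r$. For a site $q$ and a segment $\gamma$ put $\Delta(q,\gamma)=\Delta(x_q-\gamma(t_q))$, using the distance on $\T$. Note that $\Delta(q,\gamma)\ge\eps/2$. All speeds in this subsection are $O(V)$.

Call a measure on velocities \emph{spread} if it has a density $\lesssim1/|a-a_0|$ for some $a_0$. A spread measure gives mass $\lesssim r$ to every strip of width $r\ge\eps^2$. Bounded densities are spread. By \eqref{eq:coll}, under $w\,dw\,du\,d\zeta$ the difference of any two of $v,v_*,v',v_*'$ is spread. The law of a collision in the tree is at most a constant times this measure.

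\begin{Lemma}\label{lem:geo}
Let $\gamma$ be a fixed segment with velocity $b$. Let $\sigma$ pass within $\eps$ of $x_q$ at time $t_q$, with a velocity $a$ distributed according to a spread measure.
\begin{enumerate}[\upshape(a)]
\item The event that $\sigma$ meets $\gamma$ at some time $t$ with $|t-t_q|\ge\theta$ has measure $\lesssim\Delta(\theta)$. The event that $\sigma$ meets $\gamma$ has measure $\lesssim\Delta(q,\gamma)$.
\item For fixed $t$ and $y$, the integral of $\Delta(\sigma(t)-y)$ is $\lesssim\Delta(t-t_q)$.
\item For each fixed $\sigma$ we have $\int_0^T\Delta(\sigma(t)-\gamma(t))\,dt\lesssim\Delta(a-b)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A meeting at time $t$ implies $|c+(t-t_q)(a-b)|\le2\eps$ for one of $O(V^2)$ lifts $c\in\R^2$ of $x_q-\gamma(t_q)$. Then $a$ is within $2\eps/|t-t_q|$ of $b+\R c$, and $|c|\le2\eps+CV|t-t_q|$. This proves (a). For $r\ge\eps$, the event $|\sigma(t)-y|\le r$ has measure $\lesssim r/|t-t_q|$, and summing over dyadic $r$ gives (b). Part (c) is a direct integration for each lift.
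\end{proof}

Two segments that are in contact at time $t_q$ and move apart can meet again only by going round the torus, which takes time at least $c/V$. If their relative velocity is spread, this has measure $\lesssim\eps$ by (a). We call such an event a \emph{wrap}.

\begin{Lemma}\label{lem:self}
Explore $\TT_T$ for $\lesssim1$ steps in any adapted order. A step takes a ray whose start and velocity are known, and reveals its end and the collision there. Ignore the collisions that involve a speed above $V$, and their descendants. Then $\E\sum\Delta(a-b)\lesssim\eps$, where the sum is over the velocities of pairs of distinct revealed rays. The revealed rays fail to be self-avoiding with probability $\lesssim\eps$.
\end{Lemma}

\begin{proof}
Given the past, the difference between a new velocity and any old or other new velocity is spread. This proves the first claim. Consider a step on a ray $\sigma$ with velocity $a$. The new rays can meet $\sigma$ or one another only by a wrap. Let $\gamma$ be any other revealed ray, with velocity $b$, extended to $[0,T]$. The end time of $\sigma$ has density $\lesssim1$ on $(0,T)$. By Lemma \ref{lem:geo}(a) and (c), a new ray meets $\gamma$ with conditional probability $\lesssim\int\Delta(\sigma(t)-\gamma(t))\,dt\lesssim\Delta(a-b)$. Now use the first claim.
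\end{proof}

The lemma applies to a link with law $\Pi(ds)\Pi(ds')\rho_{ss'}(dg)$. Indeed, for $\delta=1$ this is the law of the link of the root, conditioned on an event of probability $\kappa$.

For a probing scheme, let $\Delta_l(\gamma)$ be the sum of $\Delta(q,\gamma)$ over the sources and the sites created up to step $l$.

\begin{Lemma}\label{lem:probe}
Every probing scheme has the following properties.
\begin{enumerate}[\upshape(a)]
\item Given $\FF_{l-1}$, the probe $P_l$ meets a fixed segment $\gamma$ with probability $\lesssim\Delta_{l-1}(\gamma)$.
\item Given $\FF_{l-1}$, for fixed $t,y$ and each segment $\sigma$ of $P_l$, the mean of $\Delta(\sigma(t)-y)$ on the event that $\sigma$ exists at time $t$ is $\lesssim\eps+\sum\Delta(t-t_q)$, the sum being over the anchors. Also $\E[\Delta_l(\gamma)-\Delta_{l-1}(\gamma)\mid\FF_{l-1}]\lesssim\eps$.
\item Up to a translation, the unconditional law of a nonempty $P_l$ is at most $n^{o(1)}$ times the law of some random family of segments viewed in an independent moving frame, whose velocity is uniform on $\{|v|\le V\}$. The velocities of two distinct segments of $P_l$ satisfy $\E\Delta(a-b)\lesssim\eps$.
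\end{enumerate}
\end{Lemma}

\begin{proof}
For stars, (a) and the first part of (b) are Lemma \ref{lem:geo}. Under $\rho_{ss'}$ each of $(a,u)$ and $(a',u')$ has a bounded density. So the same applies to the three segments of a link at each port.

Consider the two segments that follow the central collision, and fix $t'',\zeta,k$ in \eqref{eq:central}. Then $a'$ is an affine function of $a$ whose derivative is a positive multiple of the identity. Each outgoing velocity takes its $\zeta$-component from one of $a,a'$ and its $\zeta^\perp$-component from the other. So the position at any time after $t''$ is an affine function of $a$, with a symmetric derivative whose eigenvalues are at least $t''-t\ge T/3$. Hence this position has a bounded density on $\T$. The same is true for the root ray. For such a segment the first part of (b) is immediate, and cutting time into intervals of length $\eps/V$ shows that it meets $\gamma$ with probability $\lesssim\eps$.

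The second part of (b) follows from the first by integration, since the end time of a ray has conditional density $\lesssim1$.

For (c), we first show that the time and velocity of the anchor $q$ have a joint density $\lesssim1$. This is clear for a source. For the end of a ray, sum over the $\lesssim1$ choices of that ray and of its two nearest ancestors. The velocity is then a sum of a starting value and three successive increments, each with conditional density $\lesssim|\cdot|^{-1}\ind_{|\cdot|\le2V}$. This function has $L^{3/2}$ norm $\lesssim1$, so by Young's inequality the sum has density $\lesssim1$. If there are fewer ancestors, the starting value already has a bounded density. The time again has conditional density $\lesssim1$.

The law of a star is therefore $\lesssim dt\,dv\,w\,dw\,du\,d\zeta$, times a finite measure on the end times, all on a set of measure $\lesssim1$. Changing $v$ with the other parameters fixed is a change of frame. The law of a link is $\lesssim\Pi(ds)\Pi(ds')\rho_{ss'}(dg)$ up to translation. By \eqref{eq:regen} this is bounded by the analogous product measure for three collisions. The last assertion follows from \eqref{eq:coll} for stars, and from Lemma \ref{lem:self} for links.
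\end{proof}

\subsection{Proof of Theorem \ref{thm:avoid}}
Put
\[
f_l(\omega)=e^{\nu(P_l)}\ind\{\omega\text{ does not meet }P_l\},\qquad Z_l(\omega)=\E_{l-1}f_l(\omega),
\]
where $\E_l$ is the conditional expectation given $\FF_l$ with the trajectory held fixed. Both are $\lesssim1$. Call a function $U$ of the trajectory and of $\FF_l$ \emph{$l$-stable} if
\[
|U|\lesssim1\quad\text{and}\quad|U(\omega)-U(\omega')|\lesssim\sum_{\gamma\in\Gamma(\omega,\omega')}\Delta_l(\gamma),
\]
the second bound being required for all trajectories with speeds at most $V$. The next lemma is proved in Section \ref{sec:stein}.

\begin{Lemma}\label{lem:stein}
If $U$ is $l$-stable, then $|\E[(f_l-1)U]|\lesssim\eps$.
\end{Lemma}

By Lemma \ref{lem:probe}(a), $Z_l-1$ is $l$-stable. Therefore
\begin{equation}\label{eq:var}
\E(Z_l-1)^2=\E[(f_l-1)(Z_l-1)]\lesssim\eps .
\end{equation}

\emph{Step 1: truncated weights.} Let $\tilde f_l=f_l\min\{1,(1+1/K)/Z_l\}$. Then $\E_{l-1}\tilde f_l\le1+1/K$ for every trajectory. So a product of consecutive $\tilde f_l$ has conditional mean at most $3$. Put $U_l=\E_l[\Phi\prod_{j>l}\tilde f_j]\in[0,3]$. We claim that $U_l$ is $l$-stable.

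For $j\ge l$ write $\Delta_j=\Delta_l+\sum_{l<i\le j}(\Delta_i-\Delta_{i-1})$. In the $i$-th term, integrate out the weights after step $i$, use $\tilde f_i\lesssim1$ and Lemma \ref{lem:probe}(b), and then integrate out the weights before step $i$. This gives
\begin{equation}\label{eq:sites}
\E_l\Big[\big(\Delta_j(\gamma)-\Delta_l(\gamma)\big)\prod_{l<i\le j}\tilde f_i\Big]\lesssim\eps .
\end{equation}
The truncation factor is a $1$-Lipschitz function of $Z_j$. So Lemma \ref{lem:probe}(a) gives
\[
\E_{j-1}|\tilde f_j(\omega)-\tilde f_j(\omega')|\lesssim\sum_{\gamma\in\Gamma(\omega,\omega')}\Delta_{j-1}(\gamma).
\]
Write $U_l(\omega)-U_l(\omega')$ as a telescoping sum, changing one factor at a time. The last two bounds, with $\eps\le2\Delta_l$, prove the claim.

\emph{Step 2: removing the weights.} By Lemma \ref{lem:stein} and \eqref{eq:var},
\[
\E U_{l-1}=\E[\tilde f_lU_l]\ge\E[f_lU_l]-3\,\E(Z_l-1-1/K)_+\ge\E U_l-n^{-1+o(1)},
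\]
where we used $(x-1/K)_+\le Kx^2$. Let $\tilde f=\prod_l\tilde f_l(\omega)$. Summing over $l$ gives
\begin{equation}\label{eq:lower}
\E[\Phi\tilde f]\ge\E\Phi-n^{-1+o(1)}.
\end{equation}

\emph{Step 3: the sources.} Fix $d$ and work on the event of Proposition \ref{prop:insert}(ii) for $[d]$ and all the sets $[d]\setminus\{j\}$. Let $p_j$ be the measure, under $w\,dw\,du\,d\zeta$, of the collisions at $s_j$ with speeds at most $V$ for which one of the three new rays, continued to time $0$ or $T$, meets $\Gamma^{[d]}$. We claim that
\begin{equation}\label{eq:pj}
\E p_j\lesssim\eps .
\end{equation}
The position $x_j$ is uniform and independent of $\Gamma^{[d]\setminus\{j\}}$. By Lemma \ref{lem:geo}(a), meetings with that family contribute $\lesssim\eps$. This settles the case $j>d$.

For $j\le d$, let $\theta$ be the time for which the particle added at $s_j$ travels backward before its first collision. The other particles have speeds at most $V$ and $x_j$ is uniform, so $\prob(\theta\le r)\lesssim\eps+r$. At times after $t_j-\theta$, the family $\Gamma^{[d]}$ consists of $\Gamma^{[d]\setminus\{j\}}$ and this free flight, which the new rays can meet only by a wrap. Meetings at earlier times contribute $\lesssim\E\Delta(\theta)\lesssim\eps$, by Lemma \ref{lem:geo}(a). This proves \eqref{eq:pj}.

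The family $\Gamma^{[d]}$ is determined by $\omega$ and $\FF_0$. Bound the chance that $P_l$ meets it as in the proof of Lemma \ref{lem:probe}(a), but use $p_j$ for the segments that start at a source $s_j$. The other anchors are controlled by \eqref{eq:sites} with $l=0$. We obtain
\[
\E_0\big[\tilde f;\ W\text{ meets }\Gamma^{[d]}\big]\lesssim\eps+\sum_jp_j .
\]
Since $\E_0\tilde f\le3$, the exceptional events of Proposition \ref{prop:insert} also have $\tilde f$-weight $\lesssim\eps$. Sum over $d$ and remove all these events from \eqref{eq:lower}. On what remains, $\tilde f>0$ implies that $\omega^{[d]}$ does not meet $W$. As $\tilde f\le e^{\nu(W)}$, part (i) follows.

For (ii) take $K=4$. Let $Z_{12}$ be $Z_1$ for the scheme that draws a single link between $s_1$ and $s_2$, and define $Z_{34}$ likewise. By \eqref{eq:var}, $\E(Z_{12}Z_{34}-1)^2\lesssim\eps$. The integrands of $Z_{12|34}$ and $Z_{12}Z_{34}$ can differ only if $\omega^{[4]}$ is undefined, a link is not self-avoiding, a link meets $\Gamma^{[4]}$, or the two links meet. The first three events have probability $\lesssim\eps$ by Proposition \ref{prop:insert}, Lemma \ref{lem:self} and \eqref{eq:pj}. So does the last, because the relative translation of the links is uniform. All the integrands are $\lesssim1$, and (ii) follows. \qed

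\subsection{Proof of Lemma \ref{lem:stein}}\label{sec:stein}
The weight $f_l$ is a product of at most eight factors $f(\sigma)=e^{\nu(\sigma)}\ind\{\omega\text{ does not meet }\sigma\}$. By telescoping, it suffices to bound $\E[(f(\sigma)-1)U']$, where $U'$ is $U$ times some of the other factors.

Condition on $\FF_l$. Let $\sigma$ have velocity $a$ and time interval $[t_0,t_1]$, and put
\[
F(t)=\E\big[U';\ \omega\text{ does not meet }\sigma\text{ during }[t_0,t]\ \big|\ \FF_l\big].
\]
Then $|F(t_0)-\E[U'\mid\FF_l]|\lesssim\eps$. Apply \eqref{eq:flux} to the first meeting with $\sigma$. If on its right side we could replace $\omega^z$ by $\omega$ and drop admissibility, we would get $F'=-\nu(a)F$. So $F'=-\nu(a)F+\mathrm{err}$, and
\[
\big|\E[(f(\sigma)-1)U']\big|\lesssim\eps+\E\int_{t_0}^{t_1}|\mathrm{err}(t)|\,dt .
\]
Inadmissible insertions and the exceptional event of Proposition \ref{prop:insert}(i) contribute $\lesssim\eps$. Otherwise $|v|\le V$ and $\Gamma=\Gamma(\omega,\omega^z)$ has $\lesssim1$ segments. It remains to integrate
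\begin{equation}\label{eq:err}
\sum_{\gamma\in\Gamma}\Delta_l(\gamma)+\ind\{\Gamma\text{ meets }\sigma\text{ before time }t,\text{ or meets another segment of }P_l\}
\end{equation}
over $\omega$, the scheme, and $dt\,d\zeta\,M(v)\,dv$ restricted to $(a-v)\cdot\zeta>0$.

By translation invariance of $\omega$, we may write $\Gamma=\Gamma_0+\sigma(t)$. Here, for fixed $(t,\zeta,v)$, the family $\Gamma_0$ is independent of the scheme. So we can fix $\Gamma_0$ and use the randomness of the probe.

\emph{Sites.} For $\gamma_0\in\Gamma_0$ and a site $q$, the term in \eqref{eq:err} is $\Delta(x_q-\sigma(t)-\gamma_0(t_q))$. If $q$ is known at step $l-1$, use Lemma \ref{lem:probe}(b). If $q$ is created at step $l$, use Lemma \ref{lem:probe}(c). A change of frame with velocity $b$ moves $x_q-\sigma(t)$ by $(t_q-t)b$, so the average over $b$ is $\lesssim\Delta(t_q-t)$ by Lemma \ref{lem:geo}(b). In both cases the integral over $t$ is $\lesssim\eps$.

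\emph{Meetings.} Let $\theta$ be the distance from $t$ to the nearest collision of the inserted particle, in either time direction. By \eqref{eq:flux}, $\prob(\theta\le r)\le2\nu(v)r$. During $(t-\theta,t+\theta)$ the family $\Gamma$ consists only of the free flight of $z$.

For this free flight we use the randomness of $v$. Since $z$ is approaching $\sigma$ at time $t$, it can meet $\sigma$ earlier only by a wrap. By Lemma \ref{lem:geo}(a) it meets another segment $\sigma'$ of $P_l$ with measure $\lesssim\Delta(\sigma(t)-\sigma'(t))$. The integral of this over $t$ has mean $\lesssim\eps$, by Lemmas \ref{lem:geo}(c) and \ref{lem:probe}(c).

For meetings at times $t'$ with $|t'-t|\ge\theta$ we again change frame. For each segment $\sigma'$ of $P_l$, including $\sigma$, this moves $\sigma'(t')-\sigma(t)$ by $(t'-t)b$. By Lemma \ref{lem:geo}(a), the velocities $b$ that cause a meeting with $\Gamma_0$ have measure $\lesssim\Delta(\theta)$. Finally $\E\Delta(\theta)\lesssim\eps$. \qed

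\section{The blobs of the gas}\label{sec:blobs}

We return to the parameters \eqref{eq:param}. Let $(S_a,D_a)$ list the sizes and numbers of ports of the blobs of the gas, and let $\ell=\sum_aD_a$. Call a blob \emph{good} if it is a tree with at most $K$ vertices, and \emph{bad} otherwise.

\begin{Proposition}\label{prop:stats}
The expected total size of the bad blobs is $\lesssim1$. If $|h(S,D)|\le CS^2$, then
\[
n^{-3/5}\Big(\sum_aD_a\,h(S_a,D_a)-\delta\kappa n\,\E\,h(S^*,D^*+1)\Big)\longrightarrow0\quad\text{in probability}.
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: a scheme that finds the blob.} Explore the Boltzmann tree as follows. Draw the root ray, and stop if the root is a helper. Then treat the sites one at a time. If the current site is a port, draw the link, with the next unused source as its far port, and do not explore beyond it. This has the correct law by \eqref{eq:regen}. Otherwise draw the star. Discard the probe and stop if it has a speed above $V$. A blob of size $S$ is found in $S$ steps.

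We check that this is a probing scheme. Besides the probes, we have learned only that no collision drawn as a star belongs to a marked bridge. Given the whole tree without labels, this has probability $\prod(1-\delta m(g))$, the product being over the bridges that contain such a collision. At most one bridge contains the collision at the current site, and its factor lies in $[1/2,1]$. The other factors do not depend on the subtree at that site. So the conditional law of the star is at most twice its original law.

Let $\mathcal E$ be the event that the root is not a helper, $S\le K$, all speeds are at most $V$, and $W$ is self-avoiding. Whether a site is a port, or the root a helper, is decided by a bounded number of generations below it. Hence Lemma \ref{lem:self} applies, and with Lemma \ref{lem:delta} it gives $\prob(\mathcal E)\ge1-\delta\kappa-n^{-1+o(1)}$.

\emph{Step 2: a lower bound.} Suppose that $\mathcal E$ holds and that $\omega^{[D]}$ is defined and does not meet $W$. Then $W$ and $\omega^{[D]}$, glued at the far ports, form a trajectory of hard discs. Its configuration at time $T$ consists of that of $\omega$ and the particles of $W$. A bridge of this trajectory that has a collision in $W$ has all its collisions in $W$, because bridges are disjoint and $W$ is attached to the rest only at its links. So the blob of the root is the one that we explored, and it is good.

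A labelled trajectory and a root particle arise in this way at most once. Apply \eqref{eq:gnz} at time $T$ to the particles of $W$. By Lemma \ref{lem:liouville}, their measure is $ne^{\nu(W)}$ times the law of the exploration. Theorem \ref{thm:avoid}(i) now gives, for every function $0\le\Phi\le1$,
\begin{equation}\label{eq:count}
\E\sum_{a\text{ good}}(S_a-D_a)\,\Phi(S_a,D_a)\ge n\,\E[\Phi(S,D);\ \text{root not a helper}]-n^{o(1)}.
\end{equation}
In the same way \eqref{eq:bridge}, with the scheme that draws one link between $s_1$ and $s_2$, gives $\E\ell\ge\delta\kappa n-n^{o(1)}$.

\emph{Step 3: conservation of mass.} The expected number of particles that are not helpers is
\[
\E N-\E\ell\le(1-\delta\kappa)n+n^{o(1)}.
\]
Comparing with \eqref{eq:count} for $\Phi=1$, we get $\E\sum_{a\text{ bad}}(S_a-D_a)\lesssim1$. This proves the first claim, as $2D_a\le S_a$. Applying \eqref{eq:count} also to $1-\Phi$ shows that it is an equality up to $n^{o(1)}$.

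Let $X$ be the sum of $D_ah(S_a,D_a)$ over the blobs with $S_a\le K$. By the first claim it differs from the full sum by $n^{o(1)}$ whp. By \eqref{eq:reroot} and the tail bound in Lemma \ref{lem:delta},
\[
|\E X-\delta\kappa n\,\E\,h(S^*,D^*+1)|\lesssim1 .
\]

\emph{Step 4: variance.} The initial configuration, with its labels, satisfies the Poincar\'e inequality (compare \cite{Wu})
\[
\operatorname{Var}X\le2n\int\E\big[(X(\omega^z)-X(\omega))^2;\ \text{admissible}\big]M(v)\,dx\,dv .
\]
To see this, consider the reversible chain in which particles die at rate one and admissible particles are born with intensity $nM$. Couple two copies in the natural way. Each discrepancy dies at rate one and creates new ones at rate at most $\pi\eps$. So their expected number decays at rate at least $1/2$, which bounds the spectral gap from below by $1/2$.

By Proposition \ref{prop:insert}(i), outside a negligible event an insertion changes the collisions of $\lesssim1$ particles. A blob changes only if it contains such a particle, or a particle that shares a bridge with one. So $X$ changes by $\lesssim1$. Since always $|X|\lesssim N$, we get $\operatorname{Var}X\lesssim n$, which completes the proof.
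\end{proof}

\section{Coupling with the configuration model}\label{sec:coupling}

\subsection{The matching of the ports}\label{sec:match}
Erase the links of all marked bridges, and forget the labels. What remains is a trajectory $\hat\omega$ in which $\ell$ particles disappear at the ports. It determines the blobs as graphs, since each port carries one helper as a leaf. The erased bridges define a perfect matching $\mm$ of the ports, and $G_n(T_n)$ is obtained by joining the blobs according to $\mm$.

\begin{Theorem}\label{thm:match}
If $\eta_n\to0$ slowly enough, then the total variation distance between the law of $\mm$ given $\hat\omega$ and the uniform law on perfect matchings tends to zero in probability.
\end{Theorem}

\begin{proof}
Write the equilibrium measure in terms of the states at time $T$, and apply \eqref{eq:bridge} to the four particles of each marked bridge. The unmarked bridges are determined by $\hat\omega$. So the joint law of $\hat\omega$, the matching and the links has the form
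\[
\Xi(d\hat\omega)\prod_{\{s,s'\}\in\mm}e^{\nu(g_{ss'})}\rho_{ss'}(dg_{ss'})\ \ind\{\text{the links are self-avoiding and do not meet }\hat\omega\}.
\]
The measure $\Xi$ contains a factor $\sqrt{\delta\kappa n}\,\Pi(ds)$ for each port, and does not depend on $\mm$. Let $w(\mm)$ be the integral of the rest over the links. The conditional law $P(\mm)$ of the matching is proportional to $w(\mm)$.

Write $\mm\sim\mm'$ if $\mm'$ is obtained from $\mm$ by replacing two pairs $\{s_1,s_2\},\{s_3,s_4\}$ with $\{s_1,s_3\},\{s_2,s_4\}$. Integrating first over these two links gives
\[
w(\mm)=\int Z_{12|34}\,d\Upsilon,\qquad w(\mm')=\int Z_{13|24}\,d\Upsilon,
\]
for one and the same measure $\Upsilon$ on the other links. Here $Z$ is as in Theorem \ref{thm:avoid}(ii), for the trajectory with four sources made of $\hat\omega$ and the other links. By the triangle inequality in $L^2(\Upsilon)$,
\[
\big(\sqrt{w(\mm)}-\sqrt{w(\mm')}\big)^2\le2\int\big[(Z_{12|34}-1)^2+(Z_{13|24}-1)^2\big]\,d\Upsilon .
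\]

Sum over the ordered quadruples of ports and the matchings of the other ports, and integrate against $\Xi$. Undo the change of variables \eqref{eq:bridge} for the other links and sum over their marks. This restores the equilibrium law at time $T$ for all particles except the eight in the two chosen bridges. The four ports contribute $(\delta\kappa n)^2\Pi^{\otimes4}$. Theorem \ref{thm:avoid}(ii) therefore gives
\begin{equation}\label{eq:dirichlet}
\E\sum_{\mm\sim\mm'}\big(\sqrt{P(\mm)}-\sqrt{P(\mm')}\big)^2\le C(\delta n)^2\,\E(Z_{12|34}-1)^2\le b_n\delta^2n .
\end{equation}
Here $b_n=n^{o(1)}$ does not depend on $\eta_n$, because $Z_{12|34}$ involves neither $K$ nor $\delta$. Our last condition on $\eta_n$ is that $b_n\delta\to0$.

The random transposition walk on the permutations of $\ell$ objects has spectral gap $2/\ell$ \cite{DS}. A uniform matching is the image of a fixed one under a uniform permutation, and a transposition either fixes $\mm$ or sends it to some $\mm'\sim\mm$. Let $p$ be the density of $P$ with respect to the uniform law. Then
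\[
d_{\rm TV}(P,\text{uniform})^2\le1-\big(\E_{\rm unif}\sqrt p\big)^2=\operatorname{Var}_{\rm unif}\sqrt p\le\frac C\ell\sum_{\mm\sim\mm'}\big(\sqrt{P(\mm)}-\sqrt{P(\mm')}\big)^2 .
\]
By Proposition \ref{prop:stats}, $\ell\ge\delta\kappa n/2$ whp. On that event the right side has expectation $O(b_n\delta)$ by \eqref{eq:dirichlet}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:match} we may join the blobs by a uniform matching. Condition on the blobs. By Proposition \ref{prop:stats}, Lemma \ref{lem:delta} and a subsequence argument, it suffices to treat deterministic blobs such that $\sum_aS_a\le2n$, $\max_aS_a\lesssim1$, the bad blobs have total size $\lesssim1$, and
\begin{equation}\label{eq:cm}
\begin{gathered}
\ell\sim\delta\kappa n,\qquad\frac1\ell\sum_aD_aS_a\sim\frac{\bar S}\delta,\qquad\frac1\ell\sum_aD_a(D_a-2)^2\sim\frac{\varsigma^2}\delta,\\
\frac1\ell\sum_aD_a(D_a-2)=\frac{(\lambda+o(1))\,\kappa^{-1/3}\varsigma^{4/3}}{\delta\,n^{1/3}} .
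\end{gathered}
\end{equation}
We use the standard exploration of the configuration model \cite{Rio,DHLS}. We give the computation because the variance $\varsigma^2/\delta$ diverges. The scales of time and space are
\[
k_0=\kappa^{2/3}\varsigma^{-2/3}\delta\,n^{2/3},\qquad h_0=\kappa^{1/3}\varsigma^{2/3}n^{1/3}.
\]

The unmatched ports of the discovered blobs are called active. When none is active, choose undiscovered blobs as new roots, with probability proportional to size, until one of them has a port. At each step, match an active port to a uniformly chosen unmatched port. Let the walk $\Sigma_k$ increase by $D_a-2$ if step $k$ discovers the blob $a$, and by $-2$ if it matches two active ports. The number of active ports is $\Sigma_k$ plus the number of ports of all roots so far. So it differs from $\Sigma_k-\min_{j\le k}\Sigma_j$ by $\lesssim1$. Components end at running minima of $\Sigma$, and consecutive such values differ by $\lesssim1$.

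Fix $C$ and let $k\le Ck_0$. Removing the discovered blobs changes each sum in \eqref{eq:cm} by $\lesssim n^{2/3}$. The increments of $\Sigma$ are thus $\lesssim1$ in absolute value, with conditional mean $\lesssim n^{-1/3}$ in absolute value and conditional variance $(1+o(1))\varsigma^2/\delta$. By Doob's inequality, whp $|\Sigma_k|$ and the number of active ports stay below $n^{1/3+o(1)}$. So does the number of roots, since each root has a port with conditional probability at least $\ell/(4n)$.

At each step, the discovered values of $S_a$ and $D_a(D_a-2)$ have conditional means $(1+o(1))\bar S/\delta$ and $(1+o(1))\varsigma^2/\delta$. By Doob's inequality again, uniformly in $k\le Ck_0$ and in probability,
\begin{equation}\label{eq:lln}
\sum_{a\text{ discovered}}S_a=\frac{k\bar S}\delta+o(n^{2/3}),\qquad\sum_{a\text{ discovered}}D_a(D_a-2)=\frac{k\varsigma^2}\delta+o(n^{2/3}).
\end{equation}
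Hence the conditional mean of the increment at step $k=sk_0$ is
\[
\frac{\lambda\,\kappa^{-1/3}\varsigma^{4/3}}{\delta\,n^{1/3}}-\frac{k\varsigma^2}{\delta^2\kappa n}+o\Big(\frac1{\delta n^{1/3}}\Big)=\frac{h_0}{k_0}\big(\lambda-s+o(1)\big).
\]
Since $k_0\varsigma^2/\delta=h_0^2$, the martingale central limit theorem gives $h_0^{-1}\Sigma_{\lfloor sk_0\rfloor}\to B_\lambda(s)$ in distribution, as a process.

A step creates a surplus edge with conditional probability equal to the number of other active ports divided by $(1+o(1))\ell$, and $k_0h_0\sim\ell$. As in \cite[Section 2]{Aldous}, the surplus edges therefore converge jointly with the walk to a Poisson process of intensity $\hat B_\lambda(s)\,ds$. By \cite[Lemmas 7 and 8]{Aldous}, the intervals between the ends of components converge to the excursion intervals of $\hat B_\lambda$.

By \eqref{eq:ab} we have $k_0\bar S/\delta=\beta^{-1/3}n^{2/3}$. Measure sizes in this unit. Then \eqref{eq:lln} shows that the pairs (total size of the earlier components, size of the component) converge vaguely on $[0,\infty)\times(0,\infty)$ to the pairs (left end, length) of the excursions. The components appear in size-biased order. For such a sequence, this convergence implies the $\ell^2$ convergence of the ordered sizes \cite[Proposition 15]{Aldous}.

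In particular, for fixed $j$, the $j$ largest components are explored by step $Ck_0$ with a probability that tends to one as $n\to\infty$ and then $C\to\infty$. Their numbers of surplus edges thus converge jointly with the sizes. Finally, the probability that a bad blob is discovered by step $Ck_0$ is at most $n^{o(1)}(k_0/\ell+n^{-2/3})+o(1)$, which tends to zero. Good blobs are trees, so whp these surplus edges account for the whole surplus in $G_n(T_n)$. \qed

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984).

\bibitem{Aldous} D. Aldous, \emph{Brownian excursions, critical random graphs and the multiplicative coalescent}, Ann. Probab. 25 (1997).

\bibitem{Alex} R. K. Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

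\bibitem{BB} A. D. Barbour and T. C. Brown, \emph{Stein's method and point process approximation}, Stochastic Process. Appl. 43 (1992).

\bibitem{BBSW} S. Bhamidi, N. Broutin, S. Sen and X. Wang, \emph{Scaling limits of random graph models at criticality: universality and the basin of attraction of the Erd\H{o}s--R\'enyi random graph}, arXiv:1411.3417.

\bibitem{BBW} S. Bhamidi, A. Budhiraja and X. Wang, \emph{The augmented multiplicative coalescent, bounded size rules and critical dynamics of random graphs}, Probab. Theory Related Fields 160 (2014).

\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond, \emph{The Brownian motion as the limit of a deterministic system of hard-spheres}, Invent. Math. 203 (2016).

\bibitem{BGSS1} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, \emph{Cluster expansion for a dilute hard sphere gas dynamics}, J. Math. Phys. 63 (2022), arXiv:2205.04110.

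\bibitem{BGSS2} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, \emph{Long-time correlations for a hard-sphere gas at equilibrium}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998).

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.

\bibitem{DHLS} S. Dhara, R. van der Hofstad, J. S. H. van Leeuwaarden and S. Sen, \emph{Critical window for the configuration model: finite third moment degrees}, Electron. J. Probab. 22 (2017).

\bibitem{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem{GKSZ} A. Gabrielov, V. Keilis-Borok, Ya. Sinai and I. Zaliapin, \emph{Statistical properties of the cluster dynamics of the systems of statistical mechanics}, in Boltzmann's Legacy, European Mathematical Society, 2008.

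\bibitem{Grad} H. Grad, \emph{Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics, Academic Press, 1963.

\bibitem{HP} D. Heydecker and R. I. A. Patterson, \emph{Bilinear coagulation equations}, arXiv:1902.07686.

\bibitem{LS} C. D. Levermore and W. Sun, \emph{Compactness of the gain parts of the linearized Boltzmann operator with weakly cutoff kernels}, Kinet. Relat. Models 3 (2010).

\bibitem{MB} C. McFadden and L.-S. Bouchard, \emph{Universality of cluster dynamics}, arXiv:1009.1191.

\bibitem{Num} E. Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem{PSW1} R. I. A. Patterson, S. Simonella and W. Wagner, \emph{Kinetic theory of cluster dynamics}, Physica D 335 (2016), arXiv:1601.05838.

\bibitem{PSW2} R. I. A. Patterson, S. Simonella and W. Wagner, \emph{A kinetic equation for the distribution of interaction clusters in rarefied gases}, J. Stat. Phys. 169 (2017).

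\bibitem{PS} M. Pulvirenti and S. Simonella, \emph{On the cardinality of collisional clusters for hard spheres at low density}, arXiv:2005.09962.

\bibitem{Rio} O. Riordan, \emph{The phase transition in the configuration model}, Combin. Probab. Comput. 21 (2012).

\bibitem{Sinai} Ya. G. Sinai, \emph{Construction of dynamics in one-dimensional systems of statistical mechanics}, Theoret. and Math. Phys. 11 (1972).

\end{thebibliography}

\end{document}
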